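\documentclass{etds}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Pointwise characteristic factors for return times and multiple averages over rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multiterm ergodic averages over rectangles whose sides tend to infinity independently. We prove that the multiterm return times theorem holds in this setting and that the Host-Kra-Ziegler factors are pointwise characteristic. For multiple averages on a single system the corresponding statement fails, even under mixing of all orders. We construct three commuting transformations, generating such a mixing action, for which a linear average of four functions tends to $0$ in norm and yet has every point of the unit circle as a limit point almost everywhere. This happens under any unbounded restriction on the eccentricity of the rectangles. In finite characteristic, already the double recurrence theorem fails in two parameters.
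\end{abstract}

\section{Introduction}

J. Bourgain's return times theorem \cite{Bou,BFKO} says that almost every orbit of a bounded function is a good weight for the pointwise ergodic theorem in every other system. D. Rudolph \cite{Rud} extended it to any number of terms. I. Assani and K. Presser \cite{AP} then showed that the factors $\mathcal Z_k$ of B. Host, B. Kra and T. Ziegler \cite{HK,Zie}, which govern norm convergence, are pointwise characteristic for Rudolph's averages. They also cautioned that a factor which is characteristic in norm is not guaranteed to be so pointwise. This paper settles what happens to these statements when there are several independent averaging parameters.

A \emph{system} $(X,\mathcal F,\mu,T)$ is a probability space with a measure preserving action $(T^n)_{n\in\Z^d}$. A \emph{rectangle} is a set $R=\prod_{i=1}^d\{1,\ldots,N_i\}$. We write $\E_{n\in R}$ for the average over $R$, and $R\to\infty$ means that $\min_iN_i\to\infty$. The basic result is due to N. Dunford \cite{Dun} and A. Zygmund \cite{Zyg}.

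\begin{theo}\label{DZ}
For every system and every $h\in L^2(\mu)$, the averages $\E_{n\in R}h(T^nx)$ converge $\mu$-a.e. as $R\to\infty$, and
$$\Big\|\sup_R\E_{n\in R}|h\circ T^n|\Big\|_2\le 2^d\|h\|_2.$$
\end{theo}

P. Zorin-Kranich proved return times theorems along a fixed tempered F{\o}lner sequence \cite{ZK1,ZK2}. Those results do not cover unrestricted rectangles, which are not nested and for which the weak type $(1,1)$ inequality fails. Our first result is the following.

\begin{theo}[Multiterm Return Times Theorem over rectangles]\label{RT}
Let $k,d\ge1$. For every system $(X,\mathcal F,\mu,T)$ and $f\in L^\infty(\mu)$ there is a set $X_f$ of full measure with the following property. For $x\in X_f$, every system $(Y_1,\mathcal G_1,\nu_1,S_1)$ and $g_1\in L^\infty(\nu_1)$, there is a set of full measure of $y_1$ such that \ldots\ for every system $(Y_k,\mathcal G_k,\nu_k,S_k)$ and $g_k\in L^\infty(\nu_k)$, the averages
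\begin{equation}\label{avg}
\E_{n\in R}\,f(T^nx)g_1(S_1^ny_1)\cdots g_k(S_k^ny_k)
\end{equation}
converge for $\nu_k$-a.e. $y_k$ as $R\to\infty$.
\end{theo}

\proc{Definition:}
A factor $\mathcal A$ of $X$ is \textbf{pointwise characteristic for the $k$-th return times averages over rectangles} if, with the quantifiers of Theorem \ref{RT}, the limit of (\ref{avg}) is $0$ whenever $\E(f|\mathcal A)=0$.
\medbreak

\begin{theo}\label{CF}
The factor $\mathcal Z_k$ is pointwise characteristic for the $k$-th return times averages over rectangles.
\end{theo}

One would expect the same behavior when all the functions are evaluated along the orbit of one point. Multiple averages over rectangles converge in norm \cite{Aus,ZK3}. The multi-parameter form of the Furstenberg-Bergelson-Leibman conjecture, as stated by J. Bourgain, M. Mirek, E. Stein and J. Wright \cite[\S1.3]{BMSW}, predicts that
$$\E_{n\in R}\prod_{j}f_j\big(T_1^{P_{1,j}(n)}\cdots T_e^{P_{e,j}(n)}x\big)$$
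converges a.e. as $R\to\infty$. Here the $f_j$ are bounded, the $P_{i,j}$ are integer polynomials and the $T_i$ generate a nilpotent group. For one function and commuting transformations this was recently proved in \cite{HKLMSW}. In one parameter, a recent preprint \cite{OAI} proves a.e. convergence of Furstenberg's averages for every mixing transformation. We show that with two parameters the prediction fails even for the strongest kind of mixing, and even for rectangles that are very nearly squares.

\begin{theo}\label{Mix}
Let $\omega:\mathbb N\to[1,\infty)$ tend to infinity. There are commuting transformations $T,S,U$ of a probability space $(X,\mathcal F,\mu)$, generating a $\Z^3$-action that is mixing of all orders, and a function $f$ with $|f|=1$ and $\int f\,d\mu=0$, such that the averages
$$A_{N,M}(x)=\frac1{NM}\sum_{n=1}^N\sum_{m=1}^M f(T^nS^mx)\,\overline f(T^nS^mU^nx)\,\overline f(T^nS^mU^mx)\,f(T^nS^mU^{n+m}x)$$
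have the following properties.
\begin{itemize}
\item They tend to $0$ in $L^2(\mu)$ as $\min(N,M)\to\infty$.
\item For $\mu$-a.e. $x$, every complex number of modulus $1$ is a limit point of $A_{N,M}(x)$ as $M\to\infty$ with $M\le N\le\omega(M)M$.
\end{itemize}
\end{theo}

The trivial factor is thus characteristic in norm for these averages and is not pointwise characteristic. In finite characteristic two functions are enough. Let $p$ be an odd prime, let $V=\bigoplus_{i\ge1}\mathbb F_p$, and let $V_N$ be the span of the first $N$ coordinates.

\begin{theo}\label{Fp}
There are a measure preserving action $T$ of $V\times V$ and a function $f$ with values $\pm1$ such that, almost everywhere, the averages
$$\E_{n\in V_N\times V_M}f(T^nx)f(T^{-n}x)$$
have upper limit at least $(p-1)/p^2$ and lower limit at most $-(p-1)/p^2$ as $\min(N,M)\to\infty$.
\end{theo}

The proof of Theorem \ref{RT} builds on the orthogonality criterion of \cite{BFKO} and on Rudolph's idea of a hierarchy of generic sequences \cite{Rud}. The covering argument of \cite{BFKO} is replaced by an estimate for dual functions in the spirit of M. Walsh's proof of norm convergence \cite{Wal}. As in \cite{AP}, convergence is used to identify the characteristic factors.

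The counterexamples use Baire category, as in \cite{dJR}, and for Theorem \ref{Mix} we use a variant of S. Tikhonov's metric on mixing systems \cite{Tik}. The quadratic map in the proof of Theorem \ref{Fp} is modeled on C. Fefferman's function $e^{ixy}$ \cite{Fef}, which is also the obstruction to the bi-parameter bilinear Hilbert transform \cite{MPTT}.

\section{The multiterm return times theorem holds over rectangles}

For a compact metric space $K$ let $\Omega_K=K^{\Z^d}$, with the shift action $\sigma$. We identify $\Omega_K\times\Omega_{K'}$ with $\Omega_{K\times K'}$. A point $a\in\Omega_K$ is \emph{generic} if $\E_{n\in R}\delta_{\sigma^na}$ converges weakly as $R\to\infty$. The limit $\nu_a$ is then invariant, and each $\sigma^ha$ is generic with the same limit. The generic points form a Borel set on which $a\mapsto\nu_a$ is Borel.

\proc{Definition:}
For all $K$ simultaneously we define subsets $G_k$ of $\Omega_K$.
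\begin{itemize}
\item $G_0$ is the set of generic points.
\item $G_{k+1}$ is the set of $a\in G_0$ such that $(a,\xi)\in G_k$ for $\nu_a$-a.e. $\xi$.
\end{itemize}
\medbreak

By induction, these sets are Borel, they are unaffected by reordering the factors of a product space $K$, and $G_{k+1}\subseteq G_k$.

\begin{lemma}\label{typical}
Every invariant probability measure $\rho$ on $\Omega_K$ satisfies $\rho(G_k)=1$ for all $k$.
\end{lemma}

\proc{Proof:}
For $k=0$, apply Theorem \ref{DZ} to a countable dense set of continuous functions. The measure $\int\delta_a\times\nu_a\,d\rho(a)$ on $\Omega_{K\times K}$ is invariant, because $\nu_{\sigma^ha}=\nu_a=\sigma^h_*\nu_a$. If it gives full measure to $G_k$, then $\rho(G_{k+1})=1$.
\ep
\medbreak

The next lemma says that a sequence which is a good weight for its own limit measure is a good weight for every system.

\begin{lemma}\label{basis}
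Let $a\in G_1\subseteq\Omega_K$, and let $\rho$ be an invariant probability measure on $\Omega_{K'}$. Then $(a,\eta)\in G_0$ for $\rho$-a.e. $\eta$.
\end{lemma}

\proc{Proof:}
Let $F\in C(\Omega_K)$ and $G\in C(\Omega_{K'})$ take values in $[-1,1]$, and put $c(n)=F(\sigma^na)$. By the Stone-Weierstrass theorem it suffices to show that
$$B_R(\eta)=\E_{n\in R}\,c(n)G(\sigma^n\eta)$$
converges $\rho$-a.e. Suppose it does not. By monotone convergence there is $\delta>0$ such that there are finite families $\mathcal R$ of rectangles, with all sides as large as we please, for which
\begin{equation}\label{osc}
\int\max_{R,R'\in\mathcal R}(B_R-B_{R'})\,d\rho\ge\delta.
\end{equation}
For such a family define a continuous function on $\Omega_K$ by
$$O_{\mathcal R}(\xi)=\max_{R,R'\in\mathcal R}\big|\E_{n\in R}\,c(n)F(\sigma^n\xi)-\E_{n\in R'}\,c(n)F(\sigma^n\xi)\big|.$$
Since $a\in G_1$, dominated convergence shows that $\int O_{\mathcal R}\,d\nu_a\to0$ as the smallest side occurring in $\mathcal R$ tends to infinity.

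Fix $J$. We will choose families $\mathcal R_1,\ldots,\mathcal R_J$ satisfying (\ref{osc}) and $\int O_{\mathcal R_j}d\nu_a<1/(4J)$. Let $R_j(\eta),R_j'(\eta)\in\mathcal R_j$ be measurable choices attaining the maximum in (\ref{osc}), and put
$$L_jh(\eta)=\E_{n\in R_j(\eta)}c(n)h(\sigma^n\eta)-\E_{n\in R'_j(\eta)}c(n)h(\sigma^n\eta).$$
By Theorem \ref{DZ}, $L_j$ has norm at most $2^{d+1}$ on $L^2(\rho)$. So $D_j=L_j^*1$ satisfies $\|D_j\|_2\le2^{d+1}$ and $\langle D_j,G\rangle\ge\delta$. Explicitly,
$$D_j=\sum_{R\in\mathcal R_j}\E_{t\in R}\,c(t)\,w_R\circ\sigma^{-t},\qquad w_R=1_{\{R_j=R\}}-1_{\{R'_j=R\}},\qquad\sum_R\|w_R\|_1\le2.$$
Changing $t$ to $t+n$ gives
$$\Big\|D_j\circ\sigma^n-\sum_{R\in\mathcal R_j}\E_{t\in R}\,c(t+n)\,w_R\circ\sigma^{-t}\Big\|_1\le2\max_{R\in\mathcal R_j}\frac{|R\triangle(R-n)|}{|R|}.$$
Let $i<j$. The operator $L_i$ involves only a finite set of $n$, and $c(t+n)=F(\sigma^n\sigma^ta)$. Hence
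$$|\langle D_i,D_j\rangle|=\Big|\int L_iD_j\,d\rho\Big|\le2\max_{R\in\mathcal R_j}\E_{t\in R}\,O_{\mathcal R_i}(\sigma^ta)+o(1),$$
where $o(1)$ refers to the smallest side in $\mathcal R_j$ tending to infinity with $\mathcal R_i$ fixed. As $a$ is generic, the right side tends to $2\int O_{\mathcal R_i}d\nu_a<1/(2J)$.

We can therefore choose the families successively so that $|\langle D_i,D_j\rangle|\le1/J$ for all $i<j$. Then
$$J\delta\le\Big\|\sum_{j=1}^JD_j\Big\|_2\le\big((4^{d+1}+1)J\big)^{1/2},$$
which is false for large $J$.
\ep
\medbreak

The induction step needs no further estimate.

\begin{lemma}\label{step}
Let $k\ge0$ and $a\in G_{k+1}$, and let $\rho$ be an invariant probability measure on $\Omega_{K'}$. Then $(a,\eta)\in G_k$ for $\rho$-a.e. $\eta$.
\end{lemma}

\proc{Proof:}
The case $k=0$ is Lemma \ref{basis}. Let $k\ge1$ and assume the statement for $k-1$. By Lemma \ref{basis}, $(a,\eta)$ is generic for a.e. $\eta$. So we may form the measure
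$$\lambda=\int\delta_\eta\times\nu_{(a,\eta)}\,d\rho(\eta)$$
on triples $(\eta,\xi,\eta')$. Its $\xi$-marginal is $\nu_a$.

We have $\nu_{(a,\sigma^h\eta)}=(\mathrm{id}\times\sigma^h)_*\nu_{(a,\eta)}$. Therefore $\lambda$ is invariant under
$$(\eta,\xi,\eta')\mapsto(\sigma^h\eta,\xi,\sigma^h\eta').$$
These maps fix $\xi$, so the conditional measure $\lambda_\xi$ of $(\eta,\eta')$ given $\xi$ is invariant for $\nu_a$-a.e. $\xi$.

For $\nu_a$-a.e. $\xi$ we also have $(a,\xi)\in G_k$. The inductive hypothesis, applied to $(a,\xi)$ and $\lambda_\xi$, gives $(a,\xi,\eta,\eta')\in G_{k-1}$ for $\lambda$-a.e. triple. In other words, for $\rho$-a.e. $\eta$ we have $((a,\eta),(\xi,\eta'))\in G_{k-1}$ for $\nu_{(a,\eta)}$-a.e. $(\xi,\eta')$. This says that $(a,\eta)\in G_k$.
\ep
\medbreak

We can now prove Theorem \ref{RT}.

\proc{Proof:}
Put $a=(f(T^nx))_n$ and $\eta_j=(g_j(S_j^ny_j))_n$. These sequences take values in closed discs, and their laws are invariant. Let $X_f$ be the set of $x$ with $a\in G_k$. It has full measure by Lemma \ref{typical}. By Lemma \ref{step}, $(a,\eta_1)\in G_{k-1}$ for a.e. $y_1$. For each such $y_1$, $(a,\eta_1,\eta_2)\in G_{k-2}$ for a.e. $y_2$, and so on. Finally $(a,\eta_1,\ldots,\eta_k)$ is generic, and (\ref{avg}) is an average of a continuous function along its orbit.
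\ep
\medbreak

\section{The $\mathcal Z_k$ factors are pointwise characteristic for the return times averages over rectangles}

We recall the seminorms of \cite{HK}, which are defined in the same way for every $d$. Write $\partial_hF=F\cdot\overline{F\circ T^h}$, and let $\mathcal I$ be the invariant $\sigma$-algebra.

\proc{Definition:}
\begin{itemize}
\item $\hk F_1=\|\E(F|\mathcal I)\|_2$.
\item $\hk F_{j+1}^{2^{j+1}}=\lim_H\E_{h\in\{1,\ldots,H\}^d}\hk{\partial_hF}_j^{2^j}$.
\item The factor $\mathcal Z_k$ is characterized by $\E(F|\mathcal Z_k)=0$ if and only if $\hk F_{k+1}=0$.
\end{itemize}
\medbreak

For $\mathbf h=(h_1,\ldots,h_j)$ put $\partial_{\mathbf h}=\partial_{h_1}\cdots\partial_{h_j}$. Let $\E_{\mathbf h}$ denote the iterated limit of averages over $h_1,\ldots,h_j$. The mean ergodic theorem gives
\begin{equation}\label{formula}
\hk F_j^{2^j}=\E_{\mathbf h}\int\partial_{\mathbf h}F\,d\mu,\qquad \hk F_{j+1}^{2^{j+1}}=\E_{\mathbf h}\hk{\partial_{\mathbf h}F}_1^2.
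\end{equation}
When necessary we show the measure as a second subscript.

\begin{lemma}\label{semi}
Let $a\in G_1$, let $\rho$ be an invariant probability measure on $\Omega_{K'}$, and let $F\in C(\Omega_K)$ and $G\in C(\Omega_{K'})$ with $|G|\le1$. Then for $j\ge1$,
$$\int\hk{F\otimes G}_{j,\nu_{(a,\eta)}}^{2^j}\,d\rho(\eta)\le\hk F_{j+1,\nu_a}^{2^j}.$$
\end{lemma}

\proc{Proof:}
By Lemma \ref{basis}, dominated convergence and the invariance of $\rho$,
\begin{eqnarray*}
\iint\partial_{\mathbf h}(F\otimes G)\,d\nu_{(a,\eta)}\,d\rho(\eta)&=&\lim_R\E_{n\in R}\,\partial_{\mathbf h}F(\sigma^na)\int\partial_{\mathbf h}G(\sigma^n\eta)\,d\rho(\eta)\\
&=&\int\partial_{\mathbf h}F\,d\nu_a\int\partial_{\mathbf h}G\,d\rho.
\end{eqnarray*}
This has modulus at most $\hk{\partial_{\mathbf h}F}_{1,\nu_a}$. Average over $\mathbf h$, and apply (\ref{formula}) and the Cauchy-Schwarz inequality.
\ep
\medbreak

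We now prove Theorem \ref{CF}.

\proc{Proof:}
Suppose that $\hk f_{k+1}=0$, and keep the notation of the proof of Theorem \ref{RT}. The law of $a$ is the average of the measures $\nu_a$. By the first formula in (\ref{formula}), the coordinate function $\xi\mapsto\xi(0)$ has vanishing $(k+1)$-st seminorm with respect to $\nu_a$ for a.e. $x$. We shrink $X_f$ accordingly.

By Lemma \ref{semi}, for a.e. $y_1$ the product of the two coordinate functions has vanishing $k$-th seminorm with respect to $\nu_{(a,\eta_1)}$. After $k$ such steps, the product of all the coordinate functions has vanishing first seminorm with respect to $\nu_{(a,\eta_1,\ldots,\eta_k)}$. Its integral is therefore $0$, and this integral is the limit of (\ref{avg}).
\ep
\medbreak

\section{The trivial factor of a mixing system need not be pointwise characteristic for multiple averages over rectangles}

Let $\T=\mathbb R/\Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\Z$. Our space is the compact group $\Omega=\T^{\Z^3}$. We write sites as $z=(p,q,w)$ and measure distances in the maximum norm. Let $T,S,U$ be the shifts in the three coordinates, and let $f(\phi)=e(\phi(0))$. Then
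$$A_{N,M}(\phi)=\frac1{NM}\sum_{n=1}^N\sum_{m=1}^Me\big(\square\phi(n,m)\big),$$
where
$$\square\phi(n,m)=\phi(n,m,0)-\phi(n,m,n)-\phi(n,m,m)+\phi(n,m,n+m).$$
Only the measure remains to be chosen. Let $\Pi$ be the compact subgroup of configurations that do not depend on $w$. The operator $\square$ vanishes on $\Pi$.

\proc{Definition:}
A probability measure on $\Omega$ is \textbf{admissible} if it is invariant under the shifts and under translation by $\Pi$. It is \textbf{$t$-dependent} if its restrictions to any two sets of sites at distance greater than $t$ are independent, and \textbf{finitely dependent} if this holds for some $t$.
\medbreak

For $\zeta\in\T$ and $s\in\mathbb N$, let $E(\zeta,s)$ be the open set of $\phi$ such that
$$|A_{N,M}(\phi)-e(\zeta)|<1/s\quad\textrm{for some }N,M\textrm{ with }s\le M\le N\le\omega(M)M.$$
The next lemma is the main step. We take many rectangles, each wider and lower than the one before, and attach a random perturbation to each. Locally every perturbation is close to an element of $\Pi$, and so it hardly changes the measure. On its own rectangle it changes $\square\phi$ by a random periodic pattern, and on all the other rectangles it has almost no effect. One of the many patterns will cancel $\square\phi$.

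\begin{lemma}\label{gate}
Let $\mu$ be admissible, and let $\zeta\in\T$ and $s\in\mathbb N$. Every weak neighborhood of $\mu$ contains an admissible measure $\nu$ with $\nu(E(\zeta,s))>1-1/s$.
\end{lemma}

\proc{Proof:}
Take a sample from $\mu$, restrict it to $[0,P)^3$, extend it periodically, and shift it by a uniformly chosen element of $[0,P)^3$. Call the result $\phi_0$. Let $\kappa$ be an independent Haar-distributed element of $\Pi$. As $P\to\infty$ the law of $\phi_0$ tends weakly to $\mu$. Since $\mu$ is admissible, so does the law of $\phi_0+\kappa$. Fix $P$ so that this law lies in the given open neighborhood. Note that $\square\phi_0$ is $P$-periodic.

Fix $\delta>0$ with $25\delta<1/s$. Put $\beta=\delta^{3+P^2}/4$, and choose $L$ with $(1-\beta)^L<\delta$. Let $\Lambda\ge2/\delta^2$ be a large integer. Choose an integer $B\ge s$ such that $\omega(M)\ge\Lambda^{2L}$ for $M\ge B$. For $1\le l\le L$ put
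$$N_l=\Lambda^{L+l}B,\qquad M_l=\Lambda^{L+1-l}B,\qquad R_l=\{1,\ldots,N_l\}\times\{1,\ldots,M_l\}.$$
Then $s\le M_l\le N_l\le\omega(M_l)M_l$ and $N_1=\Lambda M_1$.

\emph{The perturbation.} Independently of each other and of $\phi_0$ and $\kappa$, choose for each $l$:
\begin{itemize}
\item $\theta_l$ uniform in $\{0,\ldots,2N_l-1\}$;
\item $\eta_l$ uniform in $\{0,\ldots,2M_l-1\}$;
\item a $P$-periodic function $\psi_l:\Z^2\to[0,1)$ whose $P^2$ values are independent and uniform.
\end{itemize}
Let $u_l(w)$ be the least nonnegative residue of $w+\theta_l$ modulo $2N_l$, and let $v_l(q)$ be that of $q+\eta_l$ modulo $2M_l$. Define
$$a_l(w)=1_{\{u_l(w)<\delta N_l\}},\qquad b_l(w)=a_l(w)u_l(w),\qquad\Theta_l(p,q)=\frac{\psi_l(p,q)}{\max(\delta M_l,v_l(q))}.$$
Thus $0\le\Theta_l\le1/(\delta M_l)$. Let $\nu$ be the law of
$$\phi=\phi_0+\gamma+\kappa,\qquad\gamma(p,q,w)=\sum_{l=1}^L\Theta_l(p,q)b_l(w)\pmod1.$$
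All the ingredients are stationary, so $\nu$ is admissible.

Call $w$ an \emph{$l$-break} if $a_l(w)\ne a_l(w+1)$. There are two in each period, so a given interval of $m$ integers contains one with probability at most $m/N_l$. Moreover,
\begin{equation}\label{affine}
b_l(w+m)-b_l(w)=m\,a_l(w)\quad\textrm{if $[w,w+m)$ contains no $l$-break.}
\end{equation}

\emph{The measure $\nu$ is close to $\mu$.} Fix $t$. Outside an event of probability at most $2tL/N_1$, the interval $[-t,t)$ contains no break. In that case (\ref{affine}) gives
$$\|\gamma(p,q,w)-\gamma(p,q,0)\|\le\frac{Lt}{\delta M_L}\qquad(|w|\le t).$$
The configuration $(p,q,w)\mapsto\gamma(p,q,0)$ belongs to $\Pi$ and is independent of $\kappa$. Adding it does not change the law of $\phi_0+\kappa$. Since $N_1,M_L\ge\Lambda$, the measure $\nu$ tends weakly to that law as $\Lambda\to\infty$.

\emph{Each rectangle sees only its own perturbation.} Call $(n,m)$ \emph{regular} if $[0,m)\cup[n,n+m)$ contains no $j$-break for any $j$. For regular $(n,m)$, (\ref{affine}) gives
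\begin{equation}\label{box}
\square\gamma(n,m)=\sum_{j=1}^Lm\,\Theta_j(n,m)\big(a_j(n)-a_j(0)\big)\pmod1.
\end{equation}
A fixed point of $R_l$ is irregular with probability at most $2LM_1/N_1=2L/\Lambda$. By Markov's inequality, outside an event of probability at most $2L^2/(\delta\Lambda)+L/\Lambda$ both of the following hold:
\begin{itemize}
\item in every $R_l$ the proportion of irregular points is at most $\delta$;
\item for every $j\ge2$ there is no $j$-break in $[0,N_{j-1})$.
\end{itemize}
Take $\Lambda$ so large that this probability is less than $\delta$, and assume that both statements hold.

Let $(n,m)\in R_l$ be regular. The terms of (\ref{box}) with $j>l$ vanish, since $a_j(n)=a_j(0)$. The terms with $j<l$ have total size at most
$$\sum_{j<l}\frac{M_l}{\delta M_j}\le\frac2{\delta\Lambda}\le\delta.$$
Therefore
\begin{equation}\label{own}
\big\|\square\phi(n,m)-\square\phi_0(n,m)-m\,\Theta_l(n,m)(a_l(n)-a_l(0))\big\|\le\delta.
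\end{equation}

\emph{One of the perturbations is the right one.} Call $l$ \emph{successful} if
$$\theta_l<\delta N_l,\qquad\eta_l\le\delta^2M_l,\qquad\|\square\phi_0-\psi_l-\zeta\|\le\delta\ \textrm{ on }\Z^2.$$
Given $\phi_0$, these events are independent for different $l$, and each has probability at least $\beta$. So some $l$ is successful with probability greater than $1-\delta$.

For such an $l$, let $\delta N_l\le n\le N_l$ and $\delta M_l\le m\le M_l$. Then $a_l(0)=1$, $a_l(n)=0$ and $v_l(m)=m+\eta_l$. In particular
$$|m\Theta_l(n,m)-\psi_l(n,m)|\le\eta_l/m\le\delta.$$
By (\ref{own}), $\|\square\phi-\zeta\|\le3\delta$ on all but a proportion $3\delta$ of $R_l$. Hence
$$|A_{N_l,M_l}(\phi)-e(\zeta)|\le6\pi\delta+6\delta<1/s.$$
This has probability at least $1-2\delta>1-1/s$.
\ep
\medbreak

It remains to apply Lemma \ref{gate} infinitely often while keeping the measure mixing. For a finitely supported $\chi:\Z^3\to\Z$ put
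$$|\chi|=\sum_z|\chi(z)|,\qquad\widehat\mu(\chi)=\int e\Big(\sum_z\chi(z)\phi(z)\Big)d\mu(\phi).$$
Define
$$D_r(\mu,\nu)=\sup_{|\chi|\le r}|\widehat\mu(\chi)-\widehat\nu(\chi)|,\qquad D=\sum_{r\ge1}2^{-r}D_r.$$
The supremum places no restriction on the location of the support of $\chi$. Convergence in $D$ implies weak convergence, and the admissible measures are complete for $D$.

Let $\mathcal M$ be the $D$-closure of the set of finitely dependent admissible measures. It is a complete metric space, and it contains Haar measure.

Every $\mu\in\mathcal M$ is mixing of all orders. Indeed, fix $\chi_1,\ldots,\chi_k$, and let $\chi$ be a sum of translates of them by vectors whose mutual distances tend to infinity. For a finitely dependent invariant measure, $\widehat\mu(\chi)-\prod_i\widehat\mu(\chi_i)$ is eventually $0$. Since $|\chi|$ stays bounded, convergence to $0$ passes to $D$-limits. Characters span a dense subspace of $C(\Omega)$, so the claim follows.

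\begin{lemma}\label{cells}
For each admissible $\nu$ there are finitely dependent admissible measures $\nu^{H}$ that tend weakly to $\nu$ as $H\to\infty$. They can be chosen so that, for every finitely dependent admissible $\mu$ and every $r$,
$$\limsup_HD_r(\nu^H,\mu)\le rD_r(\nu,\mu).$$
\end{lemma}

\proc{Proof:}
Give each site $c$ a uniform label in $[0,1]$ and a sample $\phi_c$ from $\nu$, all independent. Let $c(z)$ be the site with the smallest label in $z+[-H,H]^3$. Let $\nu^H$ be the law of
$$z\mapsto\phi_{c(z)}(z-c(z)).$$
It is shift invariant and $2H$-dependent.

Call the level sets of $c(\cdot)$ \emph{cells}. Given the labels, the restrictions to different cells are independent, and each is distributed as under $\nu$. Hence $\nu^H$ is admissible, and
$$\widehat{\nu^H}(\chi)=\E\prod_{C\ \mathrm{cell}}\widehat\nu(\chi1_C).$$
Two sites at a given distance lie in different cells with probability tending to $0$ as $H\to\infty$. This gives the weak convergence.

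Suppose that $\mu$ is $t$-dependent and $|\chi|\le r$. At most $r$ factors in the product are nontrivial, so replacing $\nu$ by $\mu$ in it costs at most $rD_r(\nu,\mu)$. The resulting product equals $\widehat\mu(\chi)$ unless two sites of the support of $\chi$, at distance at most $t$, lie in different cells. The probability of this tends to $0$ uniformly in $\chi$.
\ep
\medbreak

The measure produced by Lemma \ref{gate} has strong correlations over some range of distances. To dilute them we use the lemma many times, with disjoint ranges, and average the results.

\begin{lemma}\label{dense}
The set $\mathcal U(\zeta,s)=\{\mu\in\mathcal M:\mu(E(\zeta,s))>1-1/s\}$ is open and dense in $\mathcal M$.
\end{lemma}

\proc{Proof:}
Since $E(\zeta,s)$ is open, the condition $\mu(E(\zeta,s))>1-1/s$ is weakly open. So $\mathcal U(\zeta,s)$ is open.

Let $\mu$ be admissible and $t_0$-dependent, and fix $r$, $J$ and $\varepsilon>0$. By Lemmas \ref{gate} and \ref{cells} we can choose successively admissible measures $\nu_1,\ldots,\nu_J$ and integers $t_i>2t_{i-1}$ such that:
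\begin{itemize}
\item $\nu_i$ is $t_i$-dependent and $\nu_i(E(\zeta,s))>1-1/s$;
\item $|\widehat{\nu_i}(\chi)-\widehat\mu(\chi)|\le\varepsilon$ whenever $|\chi|\le r$ and the support of $\chi$ has diameter at most $t_{i-1}$.
\end{itemize}
Up to translation, the second condition involves only finitely many $\chi$.

Now let $\chi$ be arbitrary with $|\chi|\le r$. For all but at most $r^2$ indices $i$, no distance between two sites of its support lies in $(t_{i-1},t_i]$. For such an $i$ the support splits into at most $r$ clusters of diameter at most $t_{i-1}$, at mutual distances greater than $t_i$. Both $\widehat{\nu_i}(\chi)$ and $\widehat\mu(\chi)$ factor over these clusters, so they differ by at most $r\varepsilon$. Thus $\nu=J^{-1}\sum_i\nu_i$ satisfies
$$D_r(\nu,\mu)\le r\varepsilon+2r^2/J,\qquad\nu(E(\zeta,s))>1-1/s.$$
By Lemma \ref{cells}, for large $H$ we have $\nu^H\in\mathcal U(\zeta,s)$ and
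$$D_r(\nu^H,\mu)\le r^2\varepsilon+2r^3/J+\varepsilon.$$
Since $D\le D_r+2^{1-r}$, taking $r$ large and then $J$ large and $\varepsilon$ small proves density.
\ep
\medbreak

We can now prove Theorem \ref{Mix}.

\proc{Proof:}
By Baire's theorem there is a measure $\mu\in\mathcal M$ that belongs to $\mathcal U(\zeta,s)$ for all rational $\zeta$ and all $s$. The sets $E(\zeta,s)$ decrease with $s$, so each has measure $1$. Hence, almost everywhere, every root of unity is a limit point of $A_{N,M}$ along the prescribed rectangles. The set of limit points is closed, so it contains the unit circle.

Admissibility implies that $\phi(0)$ is uniform on $\T$, so $\int f\,d\mu=0$. Expand $\|A_{N,M}\|_2^2$ as an average over $(n,m,n',m')$ of integrals of products of eight translates of $f$ or $\overline f$. For each fixed $t$, the proportion of quadruples for which two of the eight sites are within distance $t$ tends to $0$ as $\min(N,M)\to\infty$. Mixing of all orders now gives $\|A_{N,M}\|_2\to0$.
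\ep
\medbreak

\section{The double recurrence theorem fails over rectangles in finite characteristic}

Put $\Gamma=V\times V$ and $R_{N,M}=V_N\times V_M$. Let $\Gamma$ act on $\{\pm1\}^\Gamma$ by shifts, and let $f(\phi)=\phi(0)$. The averages in Theorem \ref{Fp} are
$$B_{N,M}(\phi)=\E_{n\in R_{N,M}}\phi(n)\phi(-n).$$
Let $\mathcal N$ be the set of probability measures invariant under the shifts, under $\phi\mapsto-\phi$, and under the reflection $\phi\mapsto\phi(-\,\cdot)$. It is nonempty and weakly compact. Put $c=(p-1)/p^2$.

\begin{lemma}\label{twist}
Let $\iota=\pm1$ and $s\in\mathbb N$. The set of $\mu\in\mathcal N$ for which
$$\mu\big(\iota B_{N,M}>c-1/s\textrm{ for some }N,M\ge s\big)>1-1/s$$
is weakly open and dense in $\mathcal N$.
\end{lemma}

\proc{Proof:}
The event is open, so the set is open. Fix $\mu\in\mathcal N$ and $H=R_{t,t}$. We construct a measure in the set that has the same marginal on $H$ as $\mu$. Let $G=R_{r,r}$ with $r\ge s$ much larger than $t$, and put $\varepsilon=|H|/|G|$.

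We first define a random function $\phi_0$ on $G$. From each pair $\{C,-C\}$ of nonzero cosets of $H$, choose one coset $C$ and fill it with an independent sample from $\mu$. On $-C$ set $\phi_0(-z)=\iota\phi_0(z)$. Fill $H$ itself with a further independent sample. On every coset of $H$, the function $\phi_0$ is distributed as under $\mu$. Put
$$\Phi(w)=\E_{z\in G}\phi_0(z)\phi_0(w-z).$$
Then $|\Phi(0)-\iota|\le2\varepsilon$.

Let $z,z',w$ be independent and uniform in $G$. Outside an event of probability $6\varepsilon$, the coset of $z$ differs from those of $\pm(w-z)$, $\pm z'$ and $\pm(w-z')$. In that case the product $\phi_0(z)\phi_0(w-z)\phi_0(z')\phi_0(w-z')$ has mean $0$, by the sign symmetry of $\mu$. Hence
\begin{equation}\label{small}
\E\,\E_{w\in G}\Phi(w)^2\le6\varepsilon.
\end{equation}

Enumerate $G$ as $\epsilon_1,\ldots,\epsilon_L$. Let $\pi:\Gamma\to G$ be the coordinate projection, and define $Q:\Gamma\to G$ by
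$$Q(x,y)=\sum_{l=1}^Lx_{r+l}\,y_{r+L+1-l}\,\epsilon_l.$$
Choose $g$ uniformly in $R_{r+L,r+L}$, independently of $\phi_0$, and put
$$\phi(z)=\phi_0\big(\pi(g+z)+Q(g+z)\big).$$
The law of $\phi$ is invariant under the shifts and under change of sign. The element $w=\pi(g)+Q(g)$ is uniform in $G$, and $\phi(z)=\phi_0(w+z)$ for $z\in G$. So $\phi$ has the required marginal on $H$.

Since $Q$ is quadratic, $Q(g+n)+Q(g-n)=2Q(g)+2Q(n)$. Also $Q$ is constant on cosets of $G$. Averaging first over $G$, we find that for $N,M\ge r$,
$$B_{N,M}(\phi)=\E_{n\in R_{N,M}}\Phi\big(2w+2Q(n)\big).$$
Choose $l$ with $\epsilon_l=-w$, and take $N=r+l$ and $M=r+L+1-l$. On $R_{N,M}$ every term of $Q$ other than the $l$-th vanishes. Therefore
$$B_{N,M}(\phi)=\E_{a,b\in\mathbb F_p}\Phi\big(2(1-ab)w\big).$$
The pairs with $ab=1$ have proportion $c$. For each other pair, $2(1-ab)w$ is uniform in $G$ and independent of $\phi_0$. By (\ref{small}),
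$$\E|B_{N,M}(\phi)-\iota c|\le2\varepsilon+\sqrt{6\varepsilon}.$$
For large $r$, Markov's inequality gives the required probability.

Finally, average the law of $\phi$ with its reflection. This gives an element of $\mathcal N$, and it changes neither the marginal on $H$ nor the law of the averages.
\ep
\medbreak

Theorem \ref{Fp} follows by taking $\mu$ in the intersection of these open dense sets over $\iota$ and $s$. As before, the events decrease with $s$ and so have measure $1$.

\proc{Remarks:}
\begin{enumerate}
\item Theorem \ref{Mix} also rules out a pointwise Szemer\'edi theorem over rectangles. The set $E=\{\phi:\|\phi(0)\|<1/10\}$ has measure $1/5$. If the four points appearing in $A_{N,M}$ all lie in $E$, then $\|\square\phi(n,m)\|<2/5$. Since $-1$ is a limit point of $A_{N,M}$, the frequency of such $(n,m)$ has lower limit $0$ almost everywhere. Its limit in norm is $5^{-4}$.
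\item Sections 2 and 3 use only three properties of rectangles: asymptotic invariance, the pointwise theorem, and the $L^2$ maximal inequality. The difference between Theorems \ref{RT} and \ref{Mix} is that in the return times theorem each new point is chosen at random after the previous ones are fixed.
\item We do not settle the one-parameter conjecture of V. Bergelson and A. Leibman \cite[\S5.5]{BL}, since Lemma \ref{gate} needs arbitrarily many pairwise incomparable rectangles. We also do not know whether integer averages over rectangles can diverge with only two or three functions, or with a single transformation. Theorem \ref{Fp} shows that a convergence proof for two functions would have to distinguish $\Z$ from $\bigoplus\mathbb F_p$.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{AP} I. Assani and K. Presser. Pointwise characteristic factors for the multiterm return times theorem. \emph{Ergodic Theory Dynam. Systems} 32 (2012), 341--360.
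\bibitem{Aus} T. Austin. On the norm convergence of non-conventional ergodic averages. \emph{Ergodic Theory Dynam. Systems} 30 (2010), 321--338.
\bibitem{BL} V. Bergelson and A. Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} 147 (2002), 429--470.
\bibitem{Bou} J. Bourgain. Temps de retour pour les syst\`emes dynamiques. \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 306 (1988), 483--485.
\bibitem{BFKO} J. Bourgain, H. Furstenberg, Y. Katznelson and D. Ornstein. Appendix on return-time sequences. \emph{Publ. Math. IH\'ES} 69 (1989), 42--45.
\bibitem{BMSW} J. Bourgain, M. Mirek, E. M. Stein and J. Wright. On a multi-parameter variant of the Bellow--Furstenberg problem. \emph{Forum Math. Pi} 11 (2023); arXiv:2209.07358.
\bibitem{dJR} A. del Junco and J. Rosenblatt. Counterexamples in ergodic theory and number theory. \emph{Math. Ann.} 245 (1979), 185--197.
\bibitem{Dun} N. Dunford. An individual ergodic theorem for non-commutative transformations. \emph{Acta Sci. Math. Szeged} 14 (1951), 1--4.
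\bibitem{Fef} C. Fefferman. On the divergence of multiple Fourier series. \emph{Bull. Amer. Math. Soc.} 77 (1971), 191--195.
\bibitem{HKLMSW} A. Hejna-{\L}y\.zwa, J. Kim, B. Langowski, M. Mirek, H. Song and J. Wright. Discrete analogues in harmonic analysis: Multi-parameter Radon averages. arXiv:2607.18160.
\bibitem{HK} B. Host and B. Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} 161 (2005), 397--488.
\bibitem{MPTT} C. Muscalu, J. Pipher, T. Tao and C. Thiele. Bi-parameter paraproducts. \emph{Acta Math.} 193 (2004), 269--296.
\bibitem{OAI} OpenAI. Pointwise multiple ergodic averages for mixing transformations. Preprint, 2026, github.com/openai/math.
\bibitem{Rud} D. Rudolph. Fully generic sequences and a multiple-term return-times theorem. \emph{Invent. Math.} 131 (1998), 199--228.
\bibitem{Tik} S. V. Tikhonov. A complete metric in the set of mixing transformations. \emph{Sb. Math.} 198 (2007), 575--596.
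\bibitem{Wal} M. Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} 175 (2012), 1667--1688.
\bibitem{Zie} T. Ziegler. Universal characteristic factors and Furstenberg averages. \emph{J. Amer. Math. Soc.} 20 (2007), 53--97.
\bibitem{ZK1} P. Zorin-Kranich. Cube spaces and the multiple term return times theorem. \emph{Ergodic Theory Dynam. Systems} 34 (2014); arXiv:1210.5202.
\bibitem{ZK2} P. Zorin-Kranich. Return times theorem for amenable groups. \emph{Israel J. Math.} 204 (2014), 85--96.
\bibitem{ZK3} P. Zorin-Kranich. Norm convergence of multiple ergodic averages on amenable groups. \emph{J. Anal. Math.} 130 (2016), 219--241.
\bibitem{Zyg} A. Zygmund. An individual ergodic theorem for non-commutative transformations. \emph{Acta Sci. Math. Szeged} 14 (1951), 103--110.
\end{thebibliography}

\end{document}
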